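\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Lc}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Obstacle scattering in every dimension]{Exponential mixing and zeta functions for obstacle scattering in every dimension via smooth models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the billiard flow outside at least three smooth strictly convex obstacles in $\R^d$ that satisfy the no-eclipse condition. We prove Dolgopyat's estimate for every H\"older potential and every $d$, without any pinching, analyticity or genericity assumption. The proof lifts the smooth model of Delarue, Sch\"utte and Weich to a space of jets, on which the temporal distance is smooth up to a negligible error. As applications we obtain exponential mixing of all equilibrium states, an exponential error term in the prime orbit theorem, a strip without Ruelle--Pollicott resonances, and the holomorphic continuation of the Dirichlet dynamical zeta function beyond its abscissa of absolute convergence.
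\end{abstract}

\maketitle

\section{Introduction}

The billiard outside several convex obstacles is a basic model of chaotic scattering. Its mixing rate and the poles of its zeta functions are governed by transfer operators depending on a frequency. The central question is whether these operators contract uniformly at high frequency. A bound of this kind is called \emph{Dolgopyat's estimate}, after \cite{Dol98}.

In the plane the estimate was proved by Stoyanov \cite{Sto01}. In dimension $d\geq3$ it has, to our knowledge, been available only under additional hypotheses, such as a pinching condition that holds when the obstacles are far apart \cite{Sto11,Sto12}; see also \cite[Section 1]{CP}. There are two difficulties. The flow is not conformal, so the stable and unstable laminations are only H\"older continuous and cylinders do not resemble balls. Moreover, the trapped set may lie in a proper submanifold, which need not be invariant \cite[Example 2.1]{Sto12}. In this article we remove the additional hypotheses.

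We first state the consequences. Let $\Omega_1,\dots,\Omega_J\subset\R^d$, with $d\geq2$ and $J\geq3$, be disjoint compact convex bodies whose boundaries are $C^\infty$ and have positive definite second fundamental form. We assume the \emph{no-eclipse condition}: the convex hull of any two obstacles is disjoint from the others. Let $\phi_t$ be the billiard flow and $\mathcal K$ its trapped set, with incoming and reflected vectors identified. For a closed trajectory $\gamma$ let $T_\gamma$, $T^\#_\gamma$, $m_\gamma$ and $\mathcal P_\gamma$ be its period, primitive period, number of reflections and linearized Poincar\'e map. The Neumann and Dirichlet dynamical zeta functions are
\[
\eta_{\rm N}(s)=\sum_\gamma\frac{T^\#_\gamma e^{-sT_\gamma}}{|\det(\mathrm{id}-\mathcal P_\gamma)|^{1/2}},\qquad
\eta_{\rm D}(s)=\sum_\gamma\frac{(-1)^{m_\gamma}T^\#_\gamma e^{-sT_\gamma}}{|\det(\mathrm{id}-\mathcal P_\gamma)|^{1/2}} .
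\]
Let $s_0$ be their abscissa of absolute convergence.

\begin{theorem}\label{thm:intro}
For every such configuration of obstacles the following holds.
\begin{enumerate}
\item[i)] The equilibrium state of any H\"older potential on $\mathcal K$ is exponentially mixing for H\"older observables.
\item[ii)] The number of primitive closed trajectories of period at most $T$ is
\[
\mathrm{li}(e^{h_{\rm top}T})+O(e^{(h_{\rm top}-c)T})
\]
for some $c>0$, where $h_{\rm top}$ is the topological entropy.
\item[iii)] For some $c>0$ the function $\eta_{\rm D}$ is holomorphic in $\mathrm{Re}\,s>s_0-c$, and $s_0$ is the only pole of $\eta_{\rm N}$ there.
\item[iv)] If $\lambda_0$ is the leading Ruelle--Pollicott resonance of the billiard in the sense of \cite{DSW}, then for some $c>0$ it is the only resonance in $\mathrm{Re}\,\lambda>\lambda_0-c$.
\end{enumerate}
\end{theorem}

All four statements follow from Theorem \ref{thm:dolgopyat}, which is Dolgopyat's estimate. Our starting point is the smooth model of Delarue, Sch\"utte and Weich \cite{DSW}, in which the billiard becomes a $C^\infty$ contact flow. We use its contact charts to bound the temporal distance from below (Section \ref{sec:setup}). We use its smoothness to lift the dynamics to jets of unstable manifolds (Section \ref{sec:jets}).

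The main obstacle is that the size of the temporal distance on a cylinder might drop abruptly when a letter is added, and so jump over the scale at which cancellation occurs. In Section \ref{sec:local} we show that this is exponentially unlikely. The reason is that, in jet space, typical cylinders lie very close to graphs of one fixed dimension, and no cylinder lies very close to a set of smaller dimension. This step replaces both pinching and any assumption that the trapped set is spread out. Section \ref{sec:gap} contains the spectral estimate and the applications.

Several ideas come from earlier work. The cancellation argument is Dolgopyat's. For contact Anosov flows it was developed by Liverani \cite{Liv04} and Stoyanov \cite{Sto23}. Tsujii and Zhang \cite{TZ23} treated smooth Anosov flows in dimension three; from them we take the ideas of expanding the temporal distance to high order and of asking for cancellation only at frequently recurring times. Pairing a trajectory with its mirror image is due, in infinitesimal form, to Stoyanov \cite{Sto12}. The lift to jets is a higher order version of the Grassmannian lift used by Chaubet and Petkov \cite{CP}, and the semialgebraic estimates are in the spirit of Yomdin \cite{Yom87}. Our constants are not effective. We make no claim about resonances of the Laplacian, for which see \cite{PeS10}.

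\section{Geometric setup}\label{sec:setup}

Throughout, $C$ and $c$ are positive constants that may change from line to line. They may depend on orders of differentiation and on other parameters already fixed.

\subsection{The smooth model and its coding}

By \cite[Theorem 3.2, Proposition 3.7 and Remark 3.8]{DSW}, the non-grazing billiard flow is a $C^\infty$ contact flow on a smooth manifold and is hyperbolic on the compact set $\mathcal K$. Near a reflection the charts are $(q,p,t)$. Here $q$ is the point of reflection, $p$ is the tangential momentum and $t$ is the time since the reflection. The contact form is $dt+p\cdot dq$; see \cite[proof of Corollary 4.3]{DSW}.

Every bi-infinite sequence of obstacles without immediate repetitions is the itinerary of exactly one trapped trajectory \cite{Mor91}. So the flow on $\mathcal K$ is a suspension of a mixing subshift. Let $(\Sigma^+,\sigma)$ be the one-sided shift, and let $\tau$ be a H\"older function on $\Sigma^+$ cohomologous to the roof function.

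We recode so that one step is strongly hyperbolic. The vertices of a graph are the admissible strings of obstacles of a large fixed length. Its edges, called \emph{letters}, are the paths of $N_0$ consecutive transitions, with $N_0$ large. The one-sided edge shift is then conjugate to $\sigma^{N_0}$, and any two vertices, equal or not, are joined by an edge. A \emph{word} is a finite path, a \emph{past} $\eta$ is a left-infinite path, and a \emph{future} $\xi$ is a right-infinite path. All concatenations are understood to be admissible.

To each vertex attach a small flow box with coordinates $(x,y,t)$ and generator $\partial_t$, in which $x$ is approximately stable and $y$ approximately unstable. After rescaling, $x$ and $y$ range over a neighborhood of the closed unit ball $\mathbb B$. The graph transform \cite{HPS77} gives the following facts.

\begin{enumerate}
\item[(G1)] Up to translation in $t$, the local strong stable manifold of a future $\xi$ is a graph $(y,t)=(\beta_\xi(x),s_\xi(x))$. The local strong unstable manifold of a past $\eta$ is a graph $(x,t)=(g_\eta(y),t_\eta(y))$. We normalize $s_\xi(0)=t_\eta(0)=0$. The maps $\beta_\xi,g_\eta$ have slope at most $1/4$ and values in $\frac12\mathbb B$, and all four maps are bounded in every $C^r$. If two futures share their first $n$ letters, or two pasts their last $n$ letters, their graphs are $C4^{-n}$-close in $C^r$.
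\item[(G2)] Each letter $e$ gives a smooth transition $\Phi_e$ between flow boxes, commuting with translations in $t$. There is a convex, $C^\infty$-compact set $\mathcal H$ of graphs $y=\beta(x)$ that contains all $\beta_\xi$ and is preserved by the pullback $\beta\mapsto\beta^e$ under $\Phi_e$. It is defined by the above conditions on slope and range and by a bound on each derivative. One has $(\beta_\xi)^e=\beta_{e\xi}$.
\end{enumerate}

\subsection{The temporal distance}

For a past and a future at the same vertex, the graphs $x=g_\eta(y)$ and $y=\beta_\xi(x)$ meet in one point $(x,y)$. Put $\ell(\eta,\xi)=t_\eta(y)-s_\xi(x)$. The \emph{temporal distance} is
\[
\Delta(\eta,\eta';\xi,\xi')=\ell(\eta,\xi)-\ell(\eta,\xi')-\ell(\eta',\xi)+\ell(\eta',\xi').
\]
It does not depend on the flow box. The map $\Phi_e$ preserves time differences along trajectories and takes invariant graphs to translates of invariant graphs. Hence $\ell(\eta e,\xi)-\ell(\eta,e\xi)$ is a function of $\eta e$ plus a function of $e\xi$, and
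\begin{equation}\label{eq:inv}
\Delta(\eta w,\eta'w;\xi,\xi')=\Delta(\eta,\eta';w\xi,w\xi').
\end{equation}
Fix a past $\eta_a$ at each vertex $a$. Using their unstable manifolds as reference gives a one-sided roof function $\tilde\tau$ for the edge shift, cohomologous to $\sum_{j<N_0}\tau\circ\sigma^j$. For a word $u$ of length $n$ from $a$ to $a'$, its Birkhoff sum is
\begin{equation}\label{eq:roof}
\tilde\tau_n(u\xi)=\mathrm{const}(u)+\ell(\eta_{a'},\xi)-\ell(\eta_au,\xi).
\end{equation}

We measure the interaction between past and future across a word $w$ by
\[
\omega(w)=\sup_{\eta,\eta',\xi,\xi'}|\Delta(\eta,\eta';w\xi,w\xi')|,\qquad
\Theta(w)=\sup_{u,v}2^{|u|+|v|}\omega(uwv).
\]
By (G1) and \eqref{eq:inv},
\begin{equation}\label{eq:mono}
\omega(uwv)\leq\omega(w)\leq\Theta(w)\leq C4^{-|w|},\qquad \Theta(uwv)\leq2^{-|u|-|v|}\Theta(w).
\end{equation}

\begin{prop}\label{prop:nonflat}
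There is $A>0$ such that $\omega(w)\geq e^{-A|w|}$ for every nonempty word $w$.
\end{prop}

\begin{proof}
By \eqref{eq:mono} we may assume that $w$ is long. Let $W$ be the string of obstacles determined by $w$, and let $\Omega_i$ differ from its first obstacle. Choose two forward itineraries that start with $\Omega_i$, follow $W$, and then go to different obstacles. We work in the chart $(q,p,t)$ at $\Omega_i$.

Strong stable manifolds are Legendrian and are given by wave fronts. So those of our two itineraries have the form $\{t=S(q),\,p=-dS(q)\}$ and $\{t=S'(q),\,p=-dS'(q)\}$. Time reversal acts by $(q,p,t)\mapsto(q,-p,-t)$. It takes them to the strong unstable manifolds of the two mirrored backward itineraries.

A trajectory whose past mirrors its future is fixed by time reversal, so it has $p=0$ at $\Omega_i$. Thus $S$ and $S'$ have critical points $q_0$ and $q_0'$, which are close because $W$ is long. The Hessian at such a point is the sum of the second fundamental forms of the obstacle and of the stable front. Both are positive definite in a dispersing billiard; see \cite[Section 3]{Sto12}. Hence $S$ and $S'$ are uniformly convex on a ball of fixed size containing $q_0$ and $q_0'$.

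The time offset $\ell$ between the mirror image of the second manifold and the first manifold is $-\min(S+S')$, and similarly for the other three pairs. The temporal distance of these two pasts and two futures is therefore
\[
2\min(S+S')-2\min S-2\min S'\geq c|q_0-q_0'|^2 .
\]
The collision map is Lipschitz on the trapped set, and the trajectories from $(q_0,0)$ and $(q_0',0)$ hit different obstacles after $O(|w|)$ reflections. So $|q_0-q_0'|\geq e^{-C|w|}$. All four trajectories follow $W$ at the same place. By invariance under the flow, their temporal distance is at most $\omega(w)$.
\end{proof}

\section{Smooth models for the temporal distance}\label{sec:jets}

The function $\eta\mapsto\ell(\eta,\xi)$ is in general only H\"older continuous as a function of the intersection point. We therefore also record derivatives of the unstable manifold at that point.

\subsection{The lift to jets}

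For $k\geq2$ consider jets $z=(x,(\partial^\alpha g,\partial^\alpha t)_{1\leq|\alpha|\leq k})$ of graphs $y\mapsto(g(y),t(y))$. Let $\J^k$ be the compact convex set where $x\in\mathbb B$, $\|\partial g\|\leq1/4$, and the other derivatives obey bounds chosen below. For $\beta\in\mathcal H$ let $z^k_\beta(\eta)$ be the jet of $(g_\eta,t_\eta)$ at its intersection with $y=\beta(x)$. The transitions act on jets by local diffeomorphisms $f_u=f_{u,\beta}$ with
\[
z^k_\beta(\eta u)=f_u\big(z^k_{\beta^u}(\eta)\big).
\]

\begin{lem}\label{lem:jets}
The bounds can be chosen so that $f_e$ maps $\J^k$ into its interior. Then, for $|u|=n$, every $r$, and uniformly in $\beta$:
\begin{enumerate}
\item[i)] the derivatives of $f_u$ of order $1,\dots,r$ are $O(4^{-n})$, and $\|(Df_u)^{-1}\|\leq e^{A_0n}$ for some $A_0=A_0(k)\geq2$;
\item[ii)] $f_u$ is affine in the coordinates of order $k$, with a linear part of $C^r$-norm $O(4^{-kn})$.
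\end{enumerate}
\end{lem}

\begin{proof}
By the chain rule, $f_e$ is triangular for the ordering $x,\partial g,\partial t,\partial^2g,\partial^2t,\dots$, and its component of order $l\geq2$ is affine in the coordinates of order $l$. The diagonal blocks of $Df_e$ are invertible. A block of order $l$ contains $l$ factors of the inverse of the expansion along the graph. So for $N_0$ large, independently of $k$, it has norm at most $8^{-l}$, and the $x$-block has norm at most $1/8$. This allows us to choose the bounds successively. In a product of $n$ such matrices, or a derivative of it, only boundedly many factors are off-diagonal or differentiated. The resulting powers of $n$ are absorbed by replacing $8$ with $4$.
\end{proof}

We now fix $k$, whose value will be chosen in Section \ref{sec:gap}, and regard $\J=\J^k$ as a subset of $\R^m$. Write $z_\xi=z^k_{\beta_\xi}$. Let $X_\xi$ be the image of $z_\xi$, and let
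\[
X_\xi[u]=f_u(X_{u\xi})
\]
be the image of the pasts that end in $u$. This \emph{cylinder} has diameter $O(4^{-|u|})$.

For a function $F$ of the past put
\[
T_uF(\eta)=F(\eta u),\qquad \|F\|_*=\sup_u2^{|u|}\osc T_uF ,
\]
where $\osc$ is the supremum minus the infimum. For a family $F=(F_\lambda)$, all norms include a supremum over $\lambda$. We have
\begin{equation}\label{eq:star}
\|T_uF\|_*\leq2^{-|u|}\|F\|_*,\qquad \|T_u(G\circ z_\xi)\|_*\leq C4^{-|u|}\|G\|_{C^1}.
\end{equation}
Taking a geometric mean also gives
\begin{equation}\label{eq:interp}
\osc F\leq\varepsilon\ \text{ and }\ \osc T_uF\leq C4^{-|u|}\text{ for all }u\quad\Longrightarrow\quad\|F\|_*\leq(C\varepsilon)^{1/2}.
\end{equation}

\subsection{Approximation of the temporal distance}

Let $w$ be a word. For a pair $\lambda=(\xi,\xi')$ of futures whose longest common prefix has length $j$, put
\[
F^w_\lambda(\eta)=2^j\big(\ell(\eta,w\xi)-\ell(\eta,w\xi')\big).
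\]
Then $\|F^w\|_*=\Theta(w)$, and $T_uF^w=F^{uw}$ up to constants. Continue $w$ to a future $\xi_w$ in a way that depends only on its last vertex, so that $\xi_{uw}=u\xi_w$.

\begin{lem}\label{lem:approx}
For every sufficiently long $w$ there is a family $G^w$ of functions on $\J$, bounded in every $C^r$ uniformly in $w$, with $\|F^w-G^w\circ z_{\xi_w}\|_*\leq C2^{-k|w|}$.
\end{lem}

\begin{proof}
Given $z\in\J$, take the polynomial graph of degree $k$ that has the jet $z$ at $y=\beta_{\xi_w}(x)$. Define $G^w_\lambda(z)$ like $F^w_\lambda$, with this graph in place of the unstable manifold. The two intersection points involved lie within $C4^{-|w|}$ of the base point. The implicit function theorem and (G1) give $\|G^w_\lambda\|_{C^r}\leq C2^j4^{-|w|-j}$. By Taylor's formula, the difference $E=F^w_\lambda-G^w_\lambda\circ z_{\xi_w}$ satisfies $|E|\leq C2^j4^{-k|w|}$. By \eqref{eq:mono} it also satisfies $\osc T_uE\leq C2^j4^{-j-|u|}$. The geometric mean of the two bounds is $C2^{-k|w|-|u|}$.
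\end{proof}

\subsection{Smooth functions on typical cylinders}

Fix $p_0>0$. A \emph{random word} is built by adding letters on the left, each admissible letter having conditional probability at least $p_0$. We say that a random word of length $n$ \emph{typically} has a property if the probability of failure is at most $e^{-cn}$ for all large $n$. Both $c$ and the threshold for $n$ must be uniform in $\xi$, and in all functions and sets that obey the stated bounds.

\begin{lem}\label{lem:size}
For every $A'>0$ there is $r$ with the following property. If $\|G\|_{C^r(\J)}\leq1$, then a random word $u$ of length $n$ typically satisfies
\[
\sup_{X_\xi[u]}|G|\leq e^{-A'n}\qquad\text{or}\qquad\sup_{X_\xi[u]}|G|\leq2\inf_{X_\xi[u]}|G| .
\]
\end{lem}

The proof is given in Appendix \ref{app:size}. It uses no information about the shape of $X_\xi$.

\section{Construction of local models for the trapped set}\label{sec:local}

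A semialgebraic set has \emph{complexity} at most $Q$ if it is described by at most $Q$ polynomial equations and inequalities of degree at most $Q$. The standard operations on such sets keep the complexity bounded \cite{BCR}.

\subsection{The minimal dimension}

For each $r$, consider the least dimension of a $C^r$ submanifold of $\R^m$ that contains some $X_\xi$. It is nondecreasing in $r$, so it equals a constant $d_0$ for all $r\geq r_0$. Since the sets $X_\xi$ are uncountable, $d_0\geq1$. Pulling back by $f_u$ shows that no cylinder lies in a $C^{r_0}$ submanifold of dimension less than $d_0$. The next lemma makes this quantitative.

\begin{lem}\label{lem:thick}
Put $A_*=5A_0$. For every $Q$ and all sufficiently large $n$, no cylinder $X_\xi[u]$ with $|u|=n$ lies within $e^{-A_*n}$ of a semialgebraic set of dimension less than $d_0$ and complexity at most $Q$.
\end{lem}

It is important that $A_*$ does not depend on $Q$. We also need a version of the regular stratifications of \cite{KP97}.

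\begin{lem}\label{lem:cells}
Given $j,Q,r$ there is $C$ with the following property. Every semialgebraic $Z\subset\R^m$ of dimension at most $j$ and complexity at most $Q$ is covered by a set $Z'$ and at most $C$ graphs $\Gamma=\{z''=\varphi(z'),\ z'\in O\}\subset Z$, where $O$ is open in a coordinate $j$-plane. The set $Z'$ is semialgebraic, has dimension less than $j$ and complexity at most $C$, and contains $\overline\Gamma\setminus\Gamma$. Moreover,
\[
|\partial^\alpha\varphi(z')|\leq C\dist(z',\partial O)^{1-|\alpha|},\qquad1\leq|\alpha|\leq r .
\]
\end{lem}

These two lemmas are proved in Appendices \ref{app:thick} and \ref{app:cells}.

\subsection{Polynomial graphs}

\begin{defn}
A cylinder $X_\xi[u]$ with $|u|=n$ is \emph{$(j,B)$-flat of degree $D$} if there are a splitting $z=(z',z'')\in\R^j\times\R^{m-j}$ of the coordinates and a polynomial map $\varphi$, of degree at most $D$ and with coefficients at most $e^n$, such that $|z''-\varphi(z')|\leq e^{-Bn}$ on $X_\xi[u]$.
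\end{defn}

\begin{lem}\label{lem:sheets}
Let $0\leq j\leq d_0$ and $B\geq A_*$. There are $K\geq2$ and $D$ such that the following holds for every $Q$. Let $Z$ be semialgebraic of dimension at most $j$ and complexity at most $Q$, and let $|u_0|\leq n/K$. Then a random extension $u$ of $u_0$ to length $n$ typically satisfies one of:
\begin{enumerate}
\item[i)] $\dist(X_\xi[u],Z)\geq e^{-(B+1)n}$;
\item[ii)] $X_\xi[u]$ is $(j,B)$-flat of degree $D$.
\end{enumerate}
If $j<d_0$, then ii) does not occur for large $n$.
\end{lem}

\begin{proof}
The last assertion is Lemma \ref{lem:thick}. We argue by induction on $j$. Choose $D$ with $4^{-D}\leq e^{-B-2}$, and $r>D$ large enough for Lemma \ref{lem:size} with $A'=2B+6$. Apply Lemma \ref{lem:cells} to $Z$.

Let $K'$ be the constant for $j-1$ and $A_*$. (For $j=0$ the set $Z'$ is empty and we take $K'=2$.) Extend $u_0$ to length $n_1=\lceil K'n/K\rceil$. By induction, the cylinder is typically at distance at least $\rho=e^{-(A_*+1)n_1}$ from $Z'$. Extend further to a word $u_2$, of length a fixed multiple of $n_1$, whose cylinder has diameter at most $\rho^3$. Choose $K$ so large that $|u_2|\leq n/2$ and $\rho^{-r-2}\leq e^{n/2}$. This choice does not involve $Q$.

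A graph $\Gamma$ at distance at least $\rho^2$ from $X_\xi[u_2]$ is compatible with i). Any other graph has a point within $2\rho^2$ of the whole cylinder, and this point is at distance at least $\rho/2$ from $Z'$. Since $\varphi$ is Lipschitz along segments in $O$, it is defined on a ball of radius $\rho/C$ around the projection of that point. Multiplying by a cutoff, we may assume that $\varphi$ is globally defined with $\|\varphi\|_{C^r}\leq C\rho^{-r}$. On the cylinder, $\dist(z,\Gamma)$ is comparable to $|z''-\varphi(z')|$.

Apply Lemma \ref{lem:size} to each component of $e^{-n}(z''-\varphi(z'))\circ f_{u_2}$, using the remaining letters, of which there are at least $n/2$. Typically, either $|z''-\varphi(z')|\leq\frac12e^{-Bn}$ on all of $X_\xi[u]$, or $|z''-\varphi(z')|\geq ce^{-Bn}$ on all of it. If the first case occurs for some graph, replace $\varphi$ by its Taylor polynomial of degree $D$ at a point of the cylinder; this gives ii). If the second case occurs for all the graphs, we have i).
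\end{proof}

\begin{cor}\label{cor:flat}
For every $B$ there is $D$ such that, for every $\xi$, the cylinder $X_\xi[u]$ of a random word is typically $(d_0,B)$-flat of degree $D$.
\end{cor}

\begin{proof}
We may assume $B\geq A_*$. Let $r$ be large. Near one of its points, a $C^r$ submanifold realizing $d_0$ is a regular level set. Pulling back by long words, we obtain at each vertex a future $\xi_0$ and a $C^r$ submersion $H:\J\to\R^{m-d_0}$ that vanishes on $X_{\xi_0}$.

Let $n=|u|$, let $w$ consist of the first $\lceil(B+3)n\rceil$ letters of $\xi$, and put $\xi'=w\xi_0$. Then $|z_\xi-z_{\xi'}|\leq Ce^{-(B+3)n}$. So it suffices to show that $X_{\xi'}[u]$ is typically $(d_0,B+1)$-flat.

The map $H\circ f_w$ vanishes on $X_{\xi'}$ and is bounded in $C^r$. Its derivative has a right inverse of norm at most $Ce^{A_0|w|}$. Take $K$ from Lemma \ref{lem:sheets} for $d_0$ and $B+1$, and reveal a word $u_0$ of length $\lfloor n/K\rfloor$. Let $\tilde H$ be the Taylor polynomial of $H\circ f_w$ of degree $r-1$ at a point of $X_{\xi'}[u_0]$. On that cylinder the error is $O(4^{-(r-1)n/K})$ in $C^1$. If $r$ is large enough, Newton's method shows that the cylinder lies within $e^{-(B+3)n}$ of
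\[
Z=\{\tilde H=0,\ D\tilde H\text{ is onto}\}.
\]
This set has dimension $d_0$ and bounded complexity. Now apply Lemma \ref{lem:sheets}, in which alternative i) is impossible.
\end{proof}

\subsection{Absence of sudden drops}

The next proposition is the main step. The exponent $A_1$ in it does not depend on $A'$ or $B$, and this is what will allow us to iterate it.

\begin{prop}\label{prop:drop}
Put $A_1=5A_*+1$. For all $A',B>0$ and all sufficiently large $r$ the following holds. Let $G$ be a family with $\|G\|_{C^r}\leq1$, and put $F=G\circ z_\xi$. For a random word $u$ of length $2h$, typically either $\|T_uF\|_*\leq e^{-A'h}$, or there are $\gamma>0$ and a family $G'$ with
\begin{gather*}
\|G'\|_{C^r}\leq\gamma,\qquad\|T_uF-G'\circ z_{u\xi}\|_*\leq\gamma e^{-(B+1)h},\\
\|T_{u'u}F\|_*\geq\gamma e^{-A_1h}\quad\text{for all }u'\text{ with }|u'|=2h .
\end{gather*}
\end{prop}

\begin{proof}
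Take $K$ from Lemma \ref{lem:sheets} for $d_0-1$ and $A_*$. Let $n=\lfloor\varepsilon h\rfloor$, where $\varepsilon$ is so small that $Kn\leq h$ and
\[
\rho:=e^{-(A_*+2)Kn}\geq4^{-h}.
\]
Let $B'$ be large in terms of $A'$, $B$, $A_*$ and $\varepsilon$.

After $n$ letters the cylinder is typically $(d_0,B')$-flat, with some polynomial $\varphi$. Replace each $G_\lambda$ by a Taylor polynomial of high degree at a point of the cylinder, and substitute $z''=\varphi(z')$. For $r$ large we obtain polynomials $P_\lambda(z')$ of bounded degree that satisfy, on the cylinder,
\[
|G_\lambda-P_\lambda|\leq Ce^{-B'n},\qquad|\nabla P_\lambda|\leq Ce^n .
\]
Modulo constants, choose among them a basis $P_1,\dots,P_R$ of their span with nearly maximal determinant. Every $P_\lambda$ is then a constant plus a combination of the $P_i$ with coefficients at most $2$.

Let $Z_0\subset\R^{d_0}$ be the union of the zero sets of those $\partial^\alpha P_i$, $|\alpha|\geq1$, that do not vanish identically. The graph of $\varphi$ over $Z_0$ has dimension less than $d_0$. By Lemma \ref{lem:sheets}, after $Kn$ letters the cylinder is typically at distance at least $e^{-(A_*+1)Kn}$ from this graph. Its projection is then at distance at least $\rho$ from $Z_0$.

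We use an elementary fact about a real polynomial $q$ of one variable and bounded degree. If $q$ and each of its derivatives either vanishes identically or has no zero in $(-\rho,\rho)$, then $|q'(0)|\leq C|q(0)|/\rho$. Indeed, by downward induction on the order, $q'$ stays within a factor $2$ of $q'(0)$ on an interval of length $c\rho$ around $0$, and $q$ has no zero there.

Now reveal all of $u$, let $z_0$ be a point of $X_\xi[u]$, and put $\gamma=\max_i|\nabla P_i(z_0')|\leq Ce^n$. The fact just stated, applied along coordinate lines, and Taylor's formula give
\begin{equation}\label{eq:bern}
|\partial^\alpha P_\lambda|\leq C\gamma\rho^{1-|\alpha|}\quad\text{on }\{|z'-z_0'|\leq\rho\},\qquad|\alpha|\geq1 .
\end{equation}
Put $G'_\lambda=(P_\lambda-P_\lambda(z_0'))\circ f_u$. The derivatives of $f_u$ are $O(4^{-2h})$, which is much smaller than $\rho$. Hence $\|G'\|_{C^r}\leq C\gamma4^{-2h}\leq\gamma$. By \eqref{eq:interp},
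\begin{equation}\label{eq:err}
\|T_uF-G'\circ z_{u\xi}\|_*\leq Ce^{-B'n/2}.
\end{equation}
Suppose that $\|T_uF\|_*>e^{-A'h}$. Then $\gamma\geq ce^{-A'h}$. For $B'$ large, the right side of \eqref{eq:err} is therefore at most $\gamma e^{-(B+A_1+1)h}$.

Finally, choose $i$ with $|\nabla P_i(z_0')|=\gamma$. By \eqref{eq:bern}, $\nabla P_i$ is nearly constant on a ball of radius $c\rho$ around $z_0'$. Suppose that the oscillation of $P_i$ on $X_\xi[u'u]$ were at most $\gamma e^{-5A_*h}$. Then the projection of this cylinder would lie within $2e^{-5A_*h}$ of a level set of $P_i$. The cylinder itself would lie within $e^{-4A_*h}$ of the graph of $\varphi$ over that level set. As $|u'u|=4h$, this contradicts Lemma \ref{lem:thick}. So the oscillation exceeds $\gamma e^{-5A_*h}$, and \eqref{eq:err} gives the last assertion.
\end{proof}

\section{Dolgopyat's estimate and zeta functions}\label{sec:gap}

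Let $\mu$ be a Gibbs measure of a H\"older potential on the two-sided edge shift. Write $(e_i)$ for a random sequence and $e_{[i,j)}=e_i\cdots e_{j-1}$. Given all letters on one side of a position, each admissible letter at that position has probability at least some $p_0>0$. Let $b$ be large and $L=\log b$.

\subsection{Words at the critical scale}

Put
\[
j(i)=\min\{j:\Theta(e_{[i,j)})\leq1/b\},\qquad i(j)=\max\{i:\Theta(e_{[i,j)})\leq1/b\}.
\]
Both functions are nondecreasing. By Proposition \ref{prop:nonflat} and \eqref{eq:mono}, the corresponding words have lengths between $L/A$ and $C_1L$, for some constant $C_1$. We now choose $k$ so that
\begin{equation}\label{eq:k}
2^{-k/(2A)}\leq e^{-AC_1-2}.
\end{equation}
Sections \ref{sec:jets} and \ref{sec:local} apply equally to the reversed flow, with pasts and futures exchanged. We take constants that work in both directions. Put $A_2=A_1+1$ and $B=2A_2+3$, and fix $r$ as in Proposition \ref{prop:drop} for $A'=2A_2+1$ and this $B$.

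\begin{defn}
A word $w$ is \emph{left $h$-regular} if there are $\gamma>0$ and a family $G$ with
\[
\|G\|_{C^r}\leq\gamma,\qquad\|F^w-G\circ z_{\xi_w}\|_*\leq\gamma e^{-Bh},\qquad
\Theta(uw)\geq\gamma e^{-A_2h}\ \text{ for all }|u|=2h .
\]
\emph{Right $h$-regularity} is the same notion for the reversed flow.
\end{defn}

By \eqref{eq:star}, a left $h$-regular word satisfies
\begin{equation}\label{eq:reg}
2^{|u|}\Theta(uw)\leq\gamma\big(C2^{-|u|}+e^{-Bh}\big)\qquad\text{for all }u .
\end{equation}

\begin{lem}\label{lem:halve}
The following holds, and likewise on the right.
\begin{enumerate}
\item[i)] If $w$ is left $2h$-regular and $u$ is a random word of length $2h$, then $uw$ is typically left $h$-regular.
\item[ii)] There is $\varepsilon_1>0$ such that, for $\varepsilon_1L/2\leq h\leq\varepsilon_1L$, any given $e_{[i,j)}$ of length between $L/A-2h$ and $C_1L$ is left $h$-regular with probability at least $1-b^{-c}$.
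\end{enumerate}
\end{lem}

\begin{proof}
For i), normalize $\gamma=1$ and apply Proposition \ref{prop:drop} to $G$. Its first alternative is excluded, because
\[
\|T_u(G\circ z_{\xi_w})\|_*\geq e^{-2A_2h}-e^{-2Bh}>e^{-(2A_2+1)h}.
\]
For the same reason, the new constant $\gamma'$ is at least $e^{-(2A_2+2)h}$. The old error $e^{-2Bh}$ is therefore at most $\gamma'e^{-(B+1)h}$. Adding it to the new error gives $h$-regularity.

For ii), take $\varepsilon_1\leq\min(1/(8A),1/(B+1))$ and write $e_{[i,j)}=uw$ with $|u|=2h$. Then $|w|\geq L/(2A)$. By \eqref{eq:k}, the error in Lemma \ref{lem:approx} is at most $Ce^{-(AC_1+2)L}$, whereas $\Theta(uw)\geq e^{-AC_1L}$. Apply Proposition \ref{prop:drop} to a fixed multiple of $G^w$, with $A'=2(AC_1+1)/\varepsilon_1$ and a correspondingly larger order of differentiation. The first alternative is again excluded. So $\gamma'\geq ce^{-AC_1L}$, and the old error is at most $\gamma'e^{-L}\leq\gamma'e^{-(B+1)h}$.
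\end{proof}

\begin{lem}\label{lem:density}
Let $\varepsilon,C_2>0$, and let $h_0$ be large enough. With probability at least $1-b^{-c}$, for all but $\varepsilon L$ of the integers $i\in[0,C_2L]$ the word $e_{[i,j(i)-2h_0)}$ is right $h_0$-regular. The same holds for the left $h_0$-regularity of $e_{[i(j)+2h_0,j)}$, $j\in[0,C_2L]$.
\end{lem}

\begin{proof}
By symmetry it suffices to prove the first statement. Choose $\bar h=2^lh_0$ in the range of Lemma \ref{lem:halve} ii). A union bound shows that, outside an event of probability $b^{-c}$, all the words $e_{[i,j(i)-2\bar h)}$ are right $\bar h$-regular. For each exceptional $i$ there is then a scale $h\geq h_0$ such that
\begin{equation}\label{eq:fail}
e_{[i,j(i)-4h)}\text{ is right $2h$-regular, but }e_{[i,j(i)-2h)}\text{ is not right $h$-regular.}
\end{equation}
The first condition and \eqref{eq:reg} give
\[
\Theta(e_{[i,j(i)-4h)})\leq Ce^{2A_2h}\Theta(e_{[i,j(i))})\leq e^{3A_2h}/b .
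\]
By \eqref{eq:mono} there is therefore a constant $C_3$, independent of $h_0$, such that $j(i')\leq j(i)-4h$ whenever $i'\leq i-C_3h$.

Select the largest exceptional index $i_1$, with scale $h_1$. Then select the largest exceptional $i_2\leq i_1-C_3h_1$, with scale $h_2$, and so on. The intervals $I_\nu=[j(i_\nu)-4h_\nu,j(i_\nu)-2h_\nu)$ are disjoint and ordered. If there are more than $\varepsilon L$ exceptional indices, then $\sum h_\nu\geq\varepsilon L/C_3$.

Fix the indices $i_\nu$ and the intervals $I_\nu$, and reveal the letters from left to right. The event \eqref{eq:fail} for $\nu$ is determined by the letters up to the end of $I_\nu$. By Lemma \ref{lem:halve} i), its probability given the letters before $I_\nu$ is at most $e^{-ch_\nu}$. So all these events occur with probability at most $e^{-c\varepsilon L/C_3}$.

The data consist of three monotone sequences of length $O(L/h_0)$ in an interval of length $O(L)$. Their number is at most $\exp(CLh_0^{-1}\log h_0)$. For $h_0$ large, a union bound finishes the proof.
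\end{proof}

Given $c_1>0$, call a word $w$ \emph{good} if $\Theta(w)\leq1/b$, no proper prefix of $w$ has this property, and $\omega(w)\geq c_1/b$.

\begin{prop}\label{prop:good}
There is $c_1>0$ such that, with probability at least $1-b^{-c}$, the word $e_{[i,j(i))}$ is good for at least $L/2$ of the integers $i\in[0,L]$.
\end{prop}

\begin{proof}
Choose $h_0$ by Lemma \ref{lem:density} with $\varepsilon=1/4$. Let $i$ be non-exceptional and $w=e_{[i,j(i))}$. The regular prefix of $w$ has $\Theta>1/b$, so its constant satisfies $c/b\leq\gamma\leq e^{A_2h_0}\Theta(w)$. Hence $\Theta(w)\geq c_0/b$ with $c_0=c_0(h_0)$. Since $B>A_2$ and $h_0$ is large, \eqref{eq:reg} also gives, for some $N_1$,
\[
2^{|v|}\Theta(wv)\leq\Theta(w)/2\qquad\text{for }|v|\geq N_1 .
\]
By \eqref{eq:mono}, at most $C_4=1+\log_2(1/c_0)$ non-exceptional indices $i$ share a value of $j(i)$.

Apply Lemma \ref{lem:density} on the left, with $\varepsilon=1/(4C_4)$ and a scale $h_0'$ so large that $e^{(A_2-B)h_0'}\leq c_0/4$. For at least $L/2$ indices $i$, neither $i$ nor $j=j(i)$ is exceptional. For these, $i(j)\geq i$, so $w$ has a left $h_0'$-regular suffix whose constant is at most $e^{A_2h_0'}/b$. After increasing $N_1$, \eqref{eq:reg} gives
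\[
2^{|u|}\Theta(uw)\leq c_0/(2b)\leq\Theta(w)/2\qquad\text{for }|u|\geq N_1 .
\]
The supremum defining $\Theta(w)$ may thus be restricted to $|u|,|v|<N_1$. This yields $\omega(w)\geq4^{-N_1}c_0/b$.
\end{proof}

\subsection{The spectral estimate}

For $0<\vartheta<1$, let $|g|_\vartheta$ be the Lipschitz constant of $g$ for the metric in which two sequences with longest common prefix of length $n$ are at distance $\vartheta^n$. Put $\|g\|_b=\sup|g|+|g|_\vartheta/|b|$ and $\Lc_\psi g(\xi)=\sum_{\sigma\zeta=\xi}e^{\psi(\zeta)}g(\zeta)$.

\begin{theorem}\label{thm:dolgopyat}
Let $\psi$ be a real H\"older function on $\Sigma^+$ with pressure zero, and let $\vartheta$ be close enough to $1$. For every $\varepsilon>0$ there are $C,a_0,b_0>0$ and $\varrho<1$ such that
\[
\|\Lc^n_{\psi-(a+ib)\tau}g\|_b\leq C\varrho^n|b|^\varepsilon\|g\|_b\qquad\text{for }n\geq0,\ |a|\leq a_0,\ |b|\geq b_0 .
\]
\end{theorem}

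\begin{proof}
We may assume $b>0$. Passing to the $N_0$-th power and adding coboundaries only changes the constants. So we work on the edge shift, with roof $\tilde\tau$ and a normalized operator
\[
\Lc g(\xi)=\sum_ep(e\xi)g(e\xi),\qquad\Lc1=1,\quad p\geq p_0 ,
\]
whose invariant measure is $\mu$. First let $a=0$. Take $\|g\|_b\leq1$, and put $g_0=g$ and $g_l=\Lc(e^{-ib\tilde\tau}g_{l-1})$. Choose $l_0=O(L)$ with $b\vartheta^{l_0/2}\leq1/b$, and let $n=l_0+\lfloor L\rfloor$.

\emph{Step 1: majorants.} For a small constant $\delta$ we construct sets $E_l$ of futures, empty for $l<l_0$, such that
\[
M_0=1,\qquad M_l=(1-\delta\mathbf 1_{E_l})\Lc M_{l-1}
\]
satisfy $|g_l|^2\leq M_l$ for $l\leq n$. Off $E_l$ this inequality follows from the previous one by Cauchy--Schwarz.

Suppose it holds up to $l$, and let $\zeta,\zeta'$ begin with the same word $w$. By \eqref{eq:roof}, $|\tilde\tau(e\zeta)-\tilde\tau(e\zeta')|\leq\Theta(w)$. Hence
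\[
|g_l(\zeta)-g_l(\zeta')|\leq b\Theta(w)\,\Lc|g_{l-1}|(\zeta)+C\vartheta^{|w|}+\sum_ep(e\zeta)|g_{l-1}(e\zeta)-g_{l-1}(e\zeta')| .
\]
We iterate this, using $\Theta(ew)\leq\Theta(w)/2$ and $\Lc M_{l-1}^{1/2}\leq(1-\delta)^{-1/2}M_l^{1/2}$. The result is
\[
|g_l(\zeta)-g_l(\zeta')|\leq Cb\Theta(w)M_l(\zeta)^{1/2}+C\vartheta^{|w|}+b\vartheta^l .
\]
We have $M_l\geq(1-\delta)^n$. So if $\delta$ is small, $|w|\geq L/A$ and $l\geq l_0/2$, this becomes
\begin{equation}\label{eq:lip}
|g_l(\zeta)-g_l(\zeta')|\leq\big(Cb\Theta(w)+b^{-c}\big)M_l(\zeta)^{1/2}.
\end{equation}

\emph{Step 2: cancellation.} Let $w$ be good and $l\geq l_0$. Take two pasts and two futures that realize $\omega(w)$. Let $u_1,u_2$ be the last $N$ letters of the pasts, and $v_1,v_2$ the first $N$ letters of the futures after $w$. Changing the remaining letters changes $\Delta$ by at most $4\cdot2^{-N}/b$. So for $N$ large, and all $\zeta_1,\zeta_2$ beginning with $wv_1,wv_2$, formula \eqref{eq:roof} gives
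\begin{equation}\label{eq:phase}
c_1/2\leq b\,\big|\tilde\tau_N(u_1\zeta_1)-\tilde\tau_N(u_2\zeta_1)-\tilde\tau_N(u_1\zeta_2)+\tilde\tau_N(u_2\zeta_2)\big|\leq1 .
\end{equation}
We claim that, for $N$ large and then $\delta_1$ small,
\begin{equation}\label{eq:gain}
|g_l|^2\leq(1-\delta_1)\Lc^NM_{l-N}
\end{equation}
holds at $\zeta_1$ or at $\zeta_2$.

For $|u|=N$ put $y_u(\zeta)=e^{-ib\tilde\tau_N(u\zeta)}g_{l-N}(u\zeta)$, and let $p_u\geq p_0^N$ be the weight of $u$ in $\Lc^N$ at $\zeta$. Then
\[
\Lc^NM_{l-N}(\zeta)-|g_l(\zeta)|^2=\sum_up_u\big(M_{l-N}(u\zeta)-|y_u|^2\big)+\frac12\sum_{u,u'}p_up_{u'}|y_u-y_{u'}|^2 ,
\]
and all terms are nonnegative. Let $M$ be the largest of the numbers $M_{l-N}(u\zeta_1)$ and $M_{l-N}(u\zeta_2)$; say it is attained at $\zeta_1$. Suppose that \eqref{eq:gain} fails at both points. Then at each of them the $y_u$ differ from one another by at most $p_0^{-N}(\delta_1M)^{1/2}$, and $|y_u(\zeta_1)|\geq M^{1/2}/2$ for all $u$. Applying \eqref{eq:lip} to the word $uw$ gives
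\[
y_u(\zeta_2)/y_u(\zeta_1)=e^{ib(\tilde\tau_N(u\zeta_1)-\tilde\tau_N(u\zeta_2))}+O(2^{-N}+b^{-c}).
\]
The left side is independent of $u$ up to $O(p_0^{-N}\delta_1^{1/2})$. Comparing $u_1$ with $u_2$ contradicts \eqref{eq:phase}, and the claim follows.

Since $\zeta_1$ and $\zeta_2$ were arbitrary, \eqref{eq:gain} holds for all futures beginning with $wv_1$, or for all those beginning with $wv_2$. Let $E_l$ be the union of one such set for each good $w$. Take $\delta$ so small that $(1-\delta)^N\geq1-\delta_1$. Since $\Lc M_{l-1}\geq(1-\delta)^{N-1}\Lc^NM_{l-N}$, we get $|g_l|^2\leq M_l$ on $E_l$.

\emph{Step 3: decay in $L^2$.} By the invariance of $\mu$,
\[
\int|g_n|^2d\mu\leq\int M_n\,d\mu=\mathbb E\prod_{l=l_0}^n\big(1-\delta\mathbf 1_{E_l}(e_le_{l+1}\cdots)\big).
\]
Among the $l\in[l_0,n]$ for which $e_{[l,j(l))}$ is good, select successively the first one whose $j(l)$ exceeds the previously selected value by at least $N$. Only boundedly many good words share an endpoint. So by Proposition \ref{prop:good} at least $cL$ indices are selected, outside an event of probability $b^{-c}$. Because $j$ is nondecreasing, the selected values $j(l)$ are stopping times for the left-to-right filtration. At each of them the next $N$ letters lead into $E_l$ with conditional probability at least $p_0^N$. The expectation is therefore at most $b^{-c}+(1-\delta p_0^N)^{cL}$, which is bounded by a negative power of $b$.

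\emph{Step 4: conclusion.} We use the spectral gap of $\Lc$ and the Lasota--Yorke inequality \cite[Chapters 2 and 4]{PP90}. The latter gives $|g_{l+l'}|_\vartheta\leq C(b\sup|g_l|+\vartheta^{l'}|g_l|_\vartheta)$. The former gives, for some $\varrho_0<1$,
\[
|g_{n+l}|\leq\Lc^l|g_n|\leq\int|g_n|\,d\mu+Cb\varrho_0^l .
\]
Together they show that $\|g_l\|_b\leq b^{-c}$ for all $l\geq C\log b$.

Fix $l=\lceil2C\log b\rceil$. The $l$-th power of the operator with parameter $s=a+ib'$ is holomorphic in $s$. Its norm is at most a fixed power of $b$ for $|a|\leq1$ and $|b'-b|\leq1$, and it is $O(b^{-c})$ when $a=0$. By the two-constants theorem, the norm is at most $b^{-c/2}$ for $b'=b$ and $|a|$ small. Write an arbitrary power as a multiple of $l$ plus a remainder $l'<l$, which contributes at most $Ce^{C|a|l'}$. The theorem follows on taking $a_0$ small and $\varrho$ close to $1$.
\end{proof}

\begin{remark}
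Apart from Proposition \ref{prop:nonflat}, we used only that a $C^\infty$ flow has a hyperbolic basic set with a mixing Markov coding. Theorem \ref{thm:dolgopyat} therefore holds for every such set on which $\omega(w)\geq e^{-A|w|}$.
\end{remark}

\subsection{Application: mixing, counting and zeta functions}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
For $b\neq0$ the operator $\Lc_{\psi-ib\tau}$ has spectral radius less than $1$. Otherwise $b\tau$ would be cohomologous to a constant modulo $2\pi$ \cite[Chapter 4]{PP90}, and $b\Delta$ would take values in $2\pi\mathbb Z$. This is impossible, because $\omega(w)$ is positive and tends to zero. Together with Theorem \ref{thm:dolgopyat}, this is the input from which i) is derived in \cite{Dol98} and ii) in \cite{PS98}. See \cite{Sto23} for these implications with the symbolic norms used here.

For iii) and iv), let $\kappa\in\{1/2,1\}$. Let $U$ be a H\"older function on $\Sigma^+$ cohomologous to the logarithm of the unstable Jacobian of the collision map. Let $s_\kappa$ be the real number for which $-\kappa U-s_\kappa\tau$ has pressure zero, so that $s_{1/2}=s_0$. Put
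\[
Z_n(s)=\sum_{\sigma^n\xi=\xi}e^{-\kappa U_n(\xi)-s\tau_n(\xi)} .
\]
By hyperbolicity, $|\det(\mathrm{id}-\mathcal P_\gamma)|$ equals the unstable Jacobian of $\gamma$ up to a factor $1+O(e^{-cT_\gamma})$. Hence, modulo functions holomorphic in $\mathrm{Re}\,s>s_\kappa-c$,
\begin{equation}\label{eq:zeta}
\sum_\gamma\frac{(\pm1)^{m_\gamma}T^\#_\gamma e^{-sT_\gamma}}{|\det(\mathrm{id}-\mathcal P_\gamma)|^\kappa}=-\frac d{ds}\sum_{n\geq1}\frac{(\pm1)^n}nZ_n(s).
\end{equation}
For $s=s_\kappa+a+ib$ with $|b|\geq1$, Ruelle's lemma \cite[Lemma 2]{PS98} gives
\[
|Z_n(s)|\leq C|b|\sum_{l=0}^n\|\Lc^{n-l}_{-\kappa U-s\tau}\|\,(\vartheta e^{C|a|})^l ,
\]
with the operator norm taken on Lipschitz functions. By Theorem \ref{thm:dolgopyat}, the right side of \eqref{eq:zeta} therefore converges locally uniformly for $|a|$ small and $|b|$ large.

Near each point of the remaining compact part of the line $\mathrm{Re}\,s=s_\kappa$, the series continues holomorphically unless $\pm\Lc_{-\kappa U-s\tau}$ has the eigenvalue $1$ \cite[Chapters 5 and 6]{PP90}. For $b\neq0$ we have excluded this. For $b=0$ the shift is mixing, so the only eigenvalue of modulus one is the simple eigenvalue $1$. It produces a simple pole for the sign $+$ and no singularity for the sign $-$.

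Taking $\kappa=1/2$ gives iii). For $\kappa=1$ and the sign $+$, the poles of \eqref{eq:zeta} are the Ruelle--Pollicott resonances by \cite[Theorem 5.8 iii)]{DSW}. This gives iv).
\end{proof}

\appendix

\section{Technical proofs}

\subsection{Proof of Lemma \ref{lem:size}}\label{app:size}

The sets $X_\xi$ vary with $\xi$, which would spoil a compactness argument. We therefore use a single space of functions of the past that accommodates all transversals at once.

Choose $r\geq k$ with $4^{-r}\leq e^{-4(A'+1)}$. At each vertex, let $\mathcal U$ be the uniformly closed convex hull of the functions
\[
G\circ z^r_\beta,\qquad\beta\in\mathcal H,\quad\|G\|_{C^r(\J^r)}\leq1 .
\]
Its elements are uniformly bounded and satisfy $\osc T_uF\leq C4^{-|u|}$, so $\mathcal U$ is compact for uniform convergence. Let $\|\cdot\|_{\mathcal U}$ be the norm with unit ball $\mathcal U$. By Lemma \ref{lem:jets}, the operators $T_u$ are bounded in this norm, uniformly in $u$.

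We claim that for $|u|=N$,
\begin{equation}\label{eq:LY}
\|T_uF\|_{\mathcal U}\leq3\varepsilon\|F\|_{\mathcal U}+C_N\sup|T_uF|,\qquad\varepsilon=C4^{-rN},
\end{equation}
where $C$ does not depend on $N$.

Consider a generator, for which $T_u(G\circ z^r_\beta)=G\circ f_u\circ z^r_{\beta^u}$. Replace $G$ by its Taylor polynomial $P$ of degree $r-1$ at a point of $f_u(\J^r)$. The remainder has derivatives of order $l$ of size $O(4^{-(r-l)N})$ on that set, and each derivative of $f_u$ is $O(4^{-N})$. So the error in $G\circ f_u$ is $O(4^{-rN})$ in $C^r$. Next, set the coordinates of order $r$ equal to zero in $P\circ f_u$. By Lemma \ref{lem:jets} ii), this causes an error of the same size. What remains is a function $G^\circ$ of the $(r-1)$-jet alone, bounded in $C^{r+2}$.

The resulting functions $G^\circ\circ z^{r-1}_\beta$, $\beta\in\mathcal H$, form a totally bounded set for $\|\cdot\|_{\mathcal U}$. Indeed, the $G^\circ$ are precompact in $C^r$, the set $\mathcal H$ is compact, and the dependence on $\beta$ is Lipschitz. To see the last point, move along $\beta_s=\beta+s(\beta'-\beta)\in\mathcal H$. The $y$-coordinate of the intersection point has velocity $(\mathrm{id}-D\beta_s\,\partial g)^{-1}(\beta'-\beta)(x)$. Hence
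\[
\frac d{ds}\,G^\circ\circ z^{r-1}_{\beta_s}=G_s\circ z^r_{\beta_s},\qquad\|G_s\|_{C^r}\leq C\|\beta'-\beta\|_{C^r},
\]
and we integrate in $s$.

It follows that $T_u\mathcal U\subset\mathcal V+\varepsilon\mathcal U$, where $\mathcal V$ is the convex hull of finitely many functions of finite norm. (The right side is closed and convex, so it suffices to check generators.) If \eqref{eq:LY} failed, there would be $F_\nu\in\mathcal U$ with $\|T_uF_\nu\|_{\mathcal U}>3\varepsilon$ and $\sup|T_uF_\nu|\to0$. Write $T_uF_\nu=V_\nu+\varepsilon U_\nu$ with $V_\nu\in\mathcal V$ and $U_\nu\in\mathcal U$. Along a subsequence, $V_\nu\to V$ in norm and $U_\nu\to U\in\mathcal U$ uniformly. Then $V=-\varepsilon U$, so $\limsup\|T_uF_\nu\|_{\mathcal U}\leq2\varepsilon$. This contradiction proves \eqref{eq:LY}.

Fix $N$ so large that $6\varepsilon\leq e^{-3(A'+1)N}$ and all $T_u$ have norm at most $e^N$. Let $F=G\circ z_\xi$ be the function in the lemma; we may assume $F\in\mathcal U$. Reveal the random word in blocks of length $N$. Let $a_l$ and $m_l$ be the $\mathcal U$-norm and the supremum norm of the pullback of $F$ after $l$ blocks. Call block $l$ \emph{slow} if $a_l\geq6\varepsilon a_{l-1}$.

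Suppose that the first alternative of the lemma fails, and that $l'$ of the blocks are not slow. Then $ce^{-A'n}\leq e^{n}e^{-3(A'+1)Nl'}$. So for large $n$ at least $n/(2N)$ blocks are slow.

After a slow block, \eqref{eq:LY} gives $a_l\leq2C_Nm_l$. By equicontinuity of $\mathcal U$, there is then an extension of fixed length $N'$ on which $|F|\geq m_l/2$. It has conditional probability at least $p_0^{N'}$. If it occurs, the second alternative holds from then on. Slow blocks end at stopping times, and at least $cn$ of these times are $N'$ apart and precede $n-N'$. So both alternatives fail with probability at most $(1-p_0^{N'})^{cn}$. \qed

\subsection{Proof of Lemma \ref{lem:thick}}\label{app:thick}

We use two known results.

The first is the non-stationary normal form theorem \cite{GK98,Kal24}. Let $\Lambda$ be an invertible linear contraction. Consider a $C^\infty$-bounded family of sequences $(f_j)_{j\in\mathbb Z}$ of local diffeomorphisms fixing $0$, with all $Df_j(0)$ sufficiently close to $\Lambda$. (The derivatives then preserve a splitting with narrow band spectrum.) For every $r$ there are charts $\chi_j$ on a ball of uniform size, uniformly $C^r$-bounded together with their inverses, in which all the compositions $f_{i+1}\circ\dots\circ f_j$ are polynomials of degree bounded in terms of $\Lambda$.

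The second is that a Hausdorff limit of semialgebraic subsets of a ball, of bounded complexity and dimension less than $d_0$, is semialgebraic of dimension less than $d_0$ \cite{Bro92}.

Suppose that the lemma fails for some $Q$ and arbitrarily large $n$, with data $\xi,u,Z$ depending on $n$. We may assume that $u$ always starts at the same vertex. Let $e$ be a loop there, and put $\xi_j=e^ju\xi$ and $z_j=z_{\xi_j}(\cdots eee)$. The map $f_j=f_{e,\beta_{\xi_{j-1}}}$ sends $z_j$ to $z_{j-1}$. As $j\to\infty$, both $f_j$ and $z_j$ converge, uniformly in the data, to the map and the fixed point associated with the future $e^\infty$. Center the maps at the points $z_j$, and replace those with $j\leq j_0$ by the limit map. For $j_0$ large, the normal form theorem applies. We take $r>r_0$ with $4^{-(r-1)}\leq e^{-5A_0}$.

On a ball of fixed size we can now write
\[
f_{e^nu}\circ\chi_n^{-1}=\Psi\circ P .
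\]
Here $P$ is a polynomial of bounded degree with image in a ball of radius $O(4^{-n})$ about $0$, and $\Psi=f_{e^{j_0}u}\circ\chi_{j_0}^{-1}$ is bounded in $C^r$. Let $\tilde\Psi$ be the Taylor polynomial of $\Psi$ of degree $r-1$ at $0$. Then $\tilde\Psi\circ P$ is a polynomial of bounded degree and is $O(e^{-5A_0n})$-close to $\Psi\circ P$ in $C^1$. By Lemma \ref{lem:jets}, the inverse of its derivative is $O(e^{2A_0n})$. Consequently the part $Z_n$ of $(\tilde\Psi\circ P)^{-1}(Z)$ in our ball has bounded complexity and dimension less than $d_0$.

Choose $j_1$ so that $\chi_n(X_{\xi_n}[e^{j_1}])$ lies well inside the ball for all large $n$. The map $\tilde\Psi\circ P$ sends each point of this set to within $O(e^{-5A_0n})$ of $Z$. The second derivatives of this map are bounded, and $(e^{2A_0n})^2e^{-5A_0n}\to0$. So by the inverse function theorem each such point is within $O(e^{-3A_0n})$ of $Z_n$.

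Pass to a subsequence along which $\chi_n\to\chi$ in $C^{r-1}$ and $\overline{Z_n}\to Z_\infty$ in the Hausdorff metric. Since $\xi_n\to e^\infty$, we get $\chi(X_{e^\infty}[e^{j_1}])\subset Z_\infty$. Stratify $Z_\infty$ into smooth manifolds satisfying the frontier condition, and take a stratum of largest dimension among those meeting this set. It contains the image of a smaller cylinder. That cylinder lies in a $C^{r-1}$ submanifold of dimension less than $d_0$, contrary to the definition of $d_0$. \qed

\subsection{Proof of Lemma \ref{lem:cells}}\label{app:cells}

Outside a subset of dimension less than $j$, the set $Z$ is a $j$-dimensional $C^{r+1}$ manifold. Partition it according to the coordinate $j$-plane onto which the tangent space projects with the largest Jacobian. By cell decomposition \cite{BCR}, each part is, up to a set of smaller dimension, a union of boundedly many graphs with $|D\varphi|\leq C$.

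Fix finitely many directions $v$ such that symmetric tensors of order at most $r$ are determined by their values on them. Refine the decomposition so that on each graph every component of every $\partial_v^l\varphi$, $l\leq r+1$, has constant sign. Let $Z'$ consist of all discarded pieces and all frontiers. The complexities remain bounded.

Consider a segment in $O$ with direction $v$, midpoint $z'$ and length $\dist(z',\partial O)$. On it each component of $\partial_v^l\varphi$ is monotone and of constant sign. So on one half of the segment its modulus is at least its value at $z'$. Integrating over that half gives
\[
|\partial_v^l\varphi(z')|\leq C\dist(z',\partial O)^{-1}\sup|\partial_v^{l-1}\varphi| ,
\]
with the supremum taken over the segment. Induction on $l$ completes the proof. \qed

\end{document}
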